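\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\nor}{\trianglelefteq}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Syl}{Syl}
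\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSp}{PSp}

\title[Principal Blocks and Sylow 3-subgroup Generation]{Characters in Principal Blocks and the Generation of Sylow 3-subgroups for All Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Sylow $3$-subgroups of an arbitrary finite group are $2$-generated if and only if the principal $3$-block has exactly $6$ or $9$ height zero characters fixed by a certain Galois automorphism. This was conjectured by Navarro, Rizo, Schaeffer Fry and Vallejo. We deduce it from a theorem valid for every prime: the Alperin--McKay conjecture holds for principal blocks, together with its Galois refinement due to Isaacs and Navarro.
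\end{abstract}
\maketitle

\section{Introduction}

Many local/global problems ask which features of a Sylow $p$-subgroup $P$ of a finite group $G$ can be read from the character table of $G$. For the number of generators of $P$, several answers involve the Galois action on the principal $p$-block $B_0(G)$. Let $\Irr_0(B_0(G))$ be the set of irreducible characters of $p'$-degree in $B_0(G)$. Let $\sigma$ be the Galois automorphism that is trivial on $p'$-roots of unity and sends each $p$-power root of unity $\xi$ to $\xi^{1+p}$. We write $k_0(B_0(G))$ for the size of $\Irr_0(B_0(G))$, and $k_{0,\sigma}(B_0(G))$ for the number of its members fixed by $\sigma$.

Rizo, Schaeffer Fry and Vallejo \cite{RSV20} proved that $k_{0,\sigma}(B_0(G))$ detects whether $P$ is cyclic when $p\le3$. With Navarro they showed in \cite{NRSV21} that it detects $2$-generation when $p=2$, and they conjectured a criterion for $p=3$. The corresponding criterion for $|P:P'|=9$ is the main result of \cite{GRSV25}. Ketchum \cite{Ket25} proved the conjecture for almost simple groups. Ketchum, Mart\'inez, Rizo and Schaeffer Fry \cite{KMRS26} then obtained the ``if'' direction for all finite groups. Our first result is the full conjecture.

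\begin{thmA}
Let $G$ be a finite group, $p=3$ and $P\in\Syl_3(G)$. Then $|P:\Phi(P)|=9$ if and only if $k_{0,\sigma}(B_0(G))\in\{6,9\}$.
\end{thmA}

This criterion was predicted by the blockwise Galois conjecture of Isaacs and Navarro \cite[Conjecture D]{IN02}, which is part of the Alperin--McKay--Navarro conjecture \cite{Nav04}. We obtain Theorem A by proving the Isaacs--Navarro conjecture for principal blocks, at every prime. Let $\Gamma$ be the group of automorphisms of $\Q^{\mathrm{ab}}$ that fix all $p'$-roots of unity and all $p$th roots of unity. Note that $\sigma\in\Gamma$.

\begin{thmB}
Let $G$ be a finite group, $p$ a prime and $P\in\Syl_p(G)$. There is a $\Gamma$-equivariant bijection
\[\Irr_0(B_0(G))\longrightarrow\Irr_0(B_0(N_G(P))).\]
In particular, the Alperin--McKay conjecture holds for principal blocks.
\end{thmB}

Writing $k(X)$ for the class number of $X$, we obtain exact formulas. The first inequality below is Olsson's conjecture for principal blocks.

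\begin{corC}
Let $P\in\Syl_p(G)$ and $N=N_G(P)$. Then
\begin{align*}
k_0(B_0(G))&=k\big(N/P'O_{p'}(N)\big)\le|P:P'|,\\
k_{0,\sigma}(B_0(G))&=k\big(N/\Phi(P)O_{p'}(N)\big)\le|P:\Phi(P)|.
\end{align*}
\end{corC}

The block-free form of Theorem B is due to Ruhstorfer and Schaeffer Fry \cite{RSF25}, and builds on the proof of the McKay conjecture by Cabanes and Sp\"ath \cite{CS26}. Both results are essential here, so our theorems depend on the classification of finite simple groups. For $p=2$ the Alperin--McKay conjecture, without the Galois action, is Ruhstorfer's theorem \cite{Ruh25}. For groups having an abelian normal $p$-subgroup whose quotient has cyclic Sylow $p$-subgroups, the principal block statement is \cite[Theorem B]{KMRS26}. We do not treat non-principal blocks, or the larger Galois group of \cite{Nav04}.

The Alperin--McKay conjecture and Navarro's refinement were reduced to conditions on quasisimple groups by Sp\"ath \cite{Spa13} and Chen \cite{Che26}, respectively. We take a different route. For $C\nor G$ we count the characters of $G$ that lie over $B_0(C)$, and we use induction on the pair $(G,C)$. The case $C=G$ is Theorem B, and the case $C=1$ is the theorem of \cite{RSF25}. This induction needs information only on principal blocks of simple groups, and none on their covers. Its step for abelian normal subgroups follows the proof of \cite[Theorem B]{KMRS26}, and its step for non-abelian ones is modelled on \cite{IMN07}. For groups of Lie type we use a principal block version of Malle's bijection \cite{Mal07}, described through Levi subgroups as in \cite{CE94}.

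Section 2 contains general lemmas, states a condition $(*)$ on simple groups, and checks it for alternating and sporadic groups. Section 3 checks it for groups of Lie type. Section 4 carries out the induction and proves the results above.

\section{Preliminaries and initial results}

\noindent\textbf{Notes on notation:} We fix a prime $p$ and a subgroup $\Lambda\le\Gamma$. The group $\Lambda$ acts on the characters of any finite group through a finite $p$-group. It therefore has a fixed point on each $\Lambda$-stable set of characters whose size is prime to $p$. We write $G^0$ for the set of $p$-regular elements of $G$, and $\Lin_p(G)$ for the group of linear characters of $p$-power order. For a character $\chi$ of $G$, the $p$-part of $\det\chi$ is denoted by $\delta(\chi)\in\Lin_p(G)$. For $C\nor G$, let $\cX(G,C)$ be the set of $\Lambda$-fixed $\chi\in\Irr_{p'}(G)$ such that the constituents of $\chi_C$ lie in $B_0(C)$, and put $m(G,C)=|\cX(G,C)|$.
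\medskip

We first state the main results that we quote.

\begin{theorem}\label{quoted}
Let $X\nor Y$ be finite groups and $Q\in\Syl_p(X)$.
\begin{enumerate}
\item[(a)] There is a $\Gamma$-equivariant bijection $\Irr_{p'}(X)\to\Irr_{p'}(N_X(Q))$.
\item[(b)] There is an $N_Y(Q)$-equivariant bijection $\chi\mapsto\chi'$ from $\Irr_{p'}(X)$ to $\Irr_{p'}(N_X(Q))$ such that, whenever $X\le Z\le Y_\chi$, the character $\chi$ extends to $Z$ if and only if $\chi'$ extends to $N_Z(Q)$.
\end{enumerate}
Suppose now that $X$ is non-abelian simple of order divisible by $p$, and $Y=\Aut(X)$.
\begin{enumerate}
\item[(c)] There are an $N_Y(Q)$-stable subgroup $M$ with $N_X(Q)\le M<X$ and an $(N_Y(Q)\times\Gamma)$-equivariant bijection $\Irr_{p'}(X)\to\Irr_{p'}(M)$.
\item[(d)] The group $C_Y(Q)$ has a normal $p$-complement. It is a $p$-group if $X$ is of Lie type in characteristic $p$.
\end{enumerate}
\end{theorem}

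\begin{proof}
Part (a) is \cite[Theorem A]{RSF25}, where $\Gamma$ is called $\mathcal H_0$. It is proved there by verifying the condition \cite[Definition 3.1]{NSV20}, with respect to $\Gamma$, for all simple groups. Restricting the bijection in that condition to characters trivial on the center of the covering group gives (c). Part (b) follows from the central isomorphisms of character triples in \cite[Theorem B]{CS26} and \cite{Ros23}. For (d) see \cite{Gla66} if $p=2$, \cite{Gro82} if $p$ is odd, and \cite[Corollary 3.1.4]{GLS98} for the last assertion.
\end{proof}

We will often use the following test \cite[Corollary 3.25]{Nav98}: for $\chi\in\Irr(G)$,
\begin{equation}\label{test}
\chi\in\Irr(B_0(G))\iff\sum_{x\in G^0}\chi(x)\ne0.
\end{equation}
In particular, $\Irr(B_0(G))$ is stable under Galois automorphisms and under multiplication by $\Lin_p(G)$.

\begin{theorem}[Alperin--Dade \cite{Alp76,Dad77}]\label{AD}
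Let $N\nor Y$ with $p\nmid|Y:N|$, and suppose that $Y=NC_Y(Q)$ for $Q\in\Syl_p(N)$. Then restriction is a bijection $\Irr(B_0(Y))\to\Irr(B_0(N))$.
\end{theorem}

We denote the inverse of this bijection by $\theta\mapsto\hat\theta$. It commutes with Galois automorphisms and with the automorphisms of $Y$ that stabilize $N$.

\begin{lemma}\label{product}
Let $N$ and $Y$ be as in Theorem \ref{AD}, and let $\theta\in\Irr(B_0(N))$. Suppose that $N\nor C$ and that $\pi:C\to Y$ is a homomorphism which is the identity on $N$. For $\gamma\in\Irr(C/N)$, the irreducible character $(\hat\theta\circ\pi)\gamma$ lies in $B_0(C)$ if and only if $\gamma$ lies in $B_0(C/N)$.
\end{lemma}

\begin{proof}
Define a class function on $Y/N$ by $a(yN)=\sum_{z\in yN\cap Y^0}\hat\theta(z)$. If $1\ne\beta\in\Irr(Y/N)$, then $\hat\theta\beta$ is irreducible, lies over $\theta$ and differs from $\hat\theta$. It is therefore not in $B_0(Y)$, and \eqref{test} shows that $a$ is orthogonal to $\bar\beta$. Hence $a$ is constant, with value $a(N)=\sum_{z\in N^0}\theta(z)\ne0$.

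The map $x\mapsto(\pi(x),xN)$ is injective, so $x\in C$ is $p$-regular exactly when $\pi(x)$ and $xN$ are. Also, $\pi$ maps $xN$ bijectively onto $\pi(x)N$. Thus
\[\sum_{x\in C^0}\hat\theta(\pi(x))\gamma(xN)=a(N)\sum_{y\in(C/N)^0}\gamma(y),\]
and \eqref{test} gives the result.
\end{proof}

\begin{lemma}\label{shrink}
Let $C\nor G$ and $P\in\Syl_p(G)$, and put $O_C=C\cap O_{p'}(N_G(P))$. The sets $\cX(G,C)$ and $\cX(N_G(P),N_C(P))$ depend on $C$ only through $O_C$.
\end{lemma}

\begin{proof}
Let $B$ be the block of some $\chi\in\Irr_{p'}(G)$, and let $b$ be its Brauer correspondent in $N_G(P)$. Let $e$ be the principal block idempotent of $C$ over $\overline{\mathbb F}_p$. Then $B$ covers $B_0(C)$ if and only if the central character $\lambda_B$ takes the value $1$ on $e$. Moreover $\lambda_B(e)=\lambda_b(\Br_P(e))$.

As $CP/C$ is a $p$-group, $e$ is also the principal block idempotent of $CP$. By Brauer's third main theorem, $\Br_P(e)$ is the principal block idempotent of $C_{CP}(P)=Z(P)\times O_C$. Hence $\Br_P(e)=|O_C|^{-1}\sum_{x\in O_C}x$, which proves the first assertion. For the second, replace $(G,C)$ by $(N_G(P),N_C(P))$, which does not change $O_C$.
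\end{proof}

Let $X\nor Y$, and let $\varphi\in\Irr_{p'}(X)$ be fixed by $Y$ and by $\Lambda$. We say that \emph{$\varphi$ satisfies {\rm(L)} in $Y$} if, for $R\in\Syl_p(Y)$, the restriction of $\delta(\varphi)$ to $R\cap X$ extends to a $\Lambda$-fixed linear character of $R$. This is automatic if $X$ is perfect. The next lemma is a variant of \cite[Lemma 3.2]{RSF25}.

\begin{lemma}\label{extend}
Suppose that $\varphi$ satisfies {\rm(L)} in $Y$.
\begin{enumerate}
\item[(a)] The character $\delta(\varphi)$ has a $\Lambda$-fixed extension $\delta\in\Lin_p(Y)$.
\item[(b)] If $\varphi$ extends to a subgroup $Y_1\ge X$ of $p$-power index in $Y$, then $\varphi$ has a $\Lambda$-fixed extension to $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Compose the character of $R$ given by (L) with the transfer $Y\to R/R'$. This gives a $\Lambda$-fixed element of $\Lin_p(Y)$. Since $\delta(\varphi)$ is $Y$-invariant, the transfer evaluation formula shows that its restriction to $X$ is $\delta(\varphi)^{|Y:R|}$. A suitable power of it proves (a).

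By (a) and \cite[Corollary 6.27]{Isa76}, $\det\varphi$ extends to $XR$. Hence so does $\varphi$, by \cite[Theorem 6.25]{Isa76}. As $Y_1$ contains a Sylow $\ell$-subgroup of $Y$ for each $\ell\ne p$, the character $\varphi$ extends to some $\chi\in\Irr(Y)$ by \cite[Corollary 11.31]{Isa76}. Since $p\nmid\chi(1)$, we may multiply $\chi$ by an element of $\Lin_p(Y/X)$ to arrange that $\delta(\chi)=\delta$. The extensions with this property form a regular orbit of the group of linear characters of $Y/X$ of $p'$-order. Thus $\Lambda$ fixes one of them.
\end{proof}

We now formulate what we need from simple groups. Let $S$ be non-abelian simple of order divisible by $p$. Put $A=\Aut(S)$, take $Q\in\Syl_p(S)$, and let
\[J=S\,O_{p'}(C_A(Q)).\]
Then $J\nor A$ by the Frattini argument, and $J$ contains every $p'$-element of $C_A(Q)$ by Theorem \ref{quoted}(d). We call $U\le A$ \emph{admissible} if $N_A(Q)\le U$ and $M:=U\cap S$ is proper in $S$. In that case we identify $U/M$ with $\Out(S)$. Theorem \ref{AD} applies to $S\nor J$ and to $M\nor J\cap U$, and hats will denote the resulting extensions.

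\begin{definition}
The group $S$ \emph{satisfies $(*)$} if there is an admissible $U$ with the following properties.
\begin{enumerate}
\item[$(*1)$] There is a $(U\times\Gamma)$-equivariant bijection $\Omega:\Irr_0(B_0(S))\to\Irr_0(B_0(M))$.
\item[$(*2)$] Each $\Lambda$-fixed $\psi\in\Irr_0(B_0(M))$ satisfies (L) in $U_\psi$.
\item[$(*3)$] For $\theta\in\Irr_0(B_0(S))$ and $\psi\in\Irr_0(B_0(M))$, the characters $\hat\theta$ and $\hat\psi$ extend to subgroups of $p$-power index in $A_\theta$ and $U_\psi$, respectively.
\end{enumerate}
\end{definition}

As $J/S$ is a $p'$-group, $\hat\psi$ satisfies (L) whenever $\psi$ does, and likewise for $\theta$. So by Lemma \ref{extend}, condition $(*)$ implies:
\begin{equation}\label{fixedext}
\text{if $\theta$ and $\psi$ are $\Lambda$-fixed, then $\hat\theta$ and $\hat\psi$ have $\Lambda$-fixed extensions to $A_\theta$ and $U_\psi$.}
\end{equation}
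Note also that $(*3)$ is automatic when $\Out(S)$ is cyclic.

\begin{proposition}\label{selfcent}
If $C_S(Q)\le Q$, then $(*1)$ and $(*2)$ hold for some admissible $U$.
\end{proposition}

\begin{proof}
Take $M$ from Theorem \ref{quoted}(c) and put $U=MN_A(Q)$. The group $N_S(Q)$ has only one block. Hence the principal blocks of $S$ and $M$ are their only blocks of maximal defect, and Theorem \ref{quoted}(c) gives $(*1)$.

Let $\psi\in\Irr_{p'}(M)$ be $\Lambda$-fixed, and let $Q\le R\in\Syl_p(U_\psi)$. For $X\in\{S,M\}$, let $a(X)$ be the number of characters in $\Irr_{p'}(X)$ fixed by $R$ and $\Lambda$. Let $b(X)\le a(X)$ be the number of those having a $\Lambda$-fixed extension to $XR$. Characters of $XR$ of $p'$-degree restrict irreducibly to $X$. So by Gallagher's theorem, $\Irr_{p'}(XR)$ has exactly $c\,b(X)$ members fixed by $\Lambda$, where $c$ is the number of $\Lambda$-fixed linear characters of $R/Q$.

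The groups $SR$ and $MR$ have the same Sylow normalizer, since $N_{SR}(R)\le N_S(Q)R$. Thus $b(S)=b(M)$ by Theorem \ref{quoted}(a). We have $a(S)=b(S)$ by Lemma \ref{extend}, since $S$ is perfect, and $a(S)=a(M)$ by $(*1)$. Therefore $a(M)=b(M)$, so $\psi$ has a $\Lambda$-fixed extension to $MR$. Taking determinants gives $(*2)$.
\end{proof}

\begin{proposition}\label{sporadic}
The alternating groups of degree at least $7$, the sporadic groups and the Tits group satisfy $(*)$.
\end{proposition}

\begin{proof}
Here $|\Out(S)|\le2$, so $(*3)$ holds. If $p=2$ or $S$ is the Tits group, then $C_S(Q)\le Q$ by \cite[Theorem 7]{KM03} and \cite{Atlas}, and Proposition \ref{selfcent} applies.

In the remaining cases $p$ is odd, and $S$ satisfies the inductive Alperin--McKay condition by \cite[Section 8]{Spa13} and \cite{Bre}. This provides an admissible $U$ and a $U$-equivariant bijection $\Irr_0(B_0(S))\to\Irr_0(B_0(M))$. The group $\Gamma$ acts trivially on $\Irr_{p'}(S)$; see the proof of \cite[Lemma 4.2]{RSF25}. By Theorem \ref{quoted}(a) it then acts trivially on $\Irr_{p'}(M)$, so $(*1)$ holds. Finally, $(*2)$ is clear because $p\nmid|U:M|$.
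\end{proof}

\section{Groups of Lie type in non-defining characteristic}

In this section we verify $(*)$ for the simple groups of Lie type in characteristic different from $p$.

\textbf{Our Setting:} Let $\bG$ be a simple algebraic group of adjoint type in characteristic $r\ne p$, with a Steinberg endomorphism $F$. Put $G=\bG^F$, and assume that $S=O^{r'}(G)$ is simple of order divisible by $p$. For an $F$-stable subgroup $\bK$ we write $K=\bK^F$. We keep $A$, $Q$ and $J$ from Section 2. By \cite[Section 2.5]{GLS98}, we have $A=G\rtimes E$, where the group $E$ of field and graph automorphisms is either abelian or the direct product of $\Sym_3$ and a cyclic group. The group $D=G/S$ is abelian, and $\Out(S)=D\rtimes E$. Each element of $A$ is induced by a bijective endomorphism of $\bG$ commuting with $F$, so $A$ permutes the $F$-stable closed subgroups of $\bG$. We use the superscript $\epsilon=+$ for untwisted groups and $\epsilon=-$ for twisted groups.

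We begin with $(*3)$. We will use the property $A(\infty)$, whose proof was completed in \cite[Theorem A]{Spa25}. For the simple group $S$ it says that each character in $\Irr(S)$ has a $G$-conjugate $\theta$ such that $A_\theta=G_\theta E_\theta$ and $\theta$ extends to $SE_\theta$.

\begin{proposition}\label{star3}
We have $D_{p'}\le J/S$, and $(*3)$ holds for every admissible $U$.
\end{proposition}

\begin{proof}
By \cite[II.5.19]{SS70}, $Q$ normalizes an $F$-stable maximal torus $\mathbf T$, and we have $G=ST$. Coprime action gives $T_{p'}=C_{T_{p'}}(Q)[T_{p'},Q]$. The first factor lies in $J$ and the second in $S$, so $D_{p'}\le J/S$.

Let $\psi\in\Irr_0(B_0(M))$, and put $X=U_\psi/M\ge J/S$. Apply Theorem \ref{quoted}(b) to $M\nor U$ and to $S\nor A$. We obtain $\theta'\in\Irr_{p'}(S)$ with $A_{\theta'}/S=X$, such that $\theta'$ and $\psi$ extend to the preimages of the same subgroups of $X$. By $A(\infty)$ we can write $X=(X\cap D)E_1$, where $E_1$ is conjugate to a subgroup of $E$ and $\theta'$ extends to the preimage of $E_1$. Hence $\psi$ has an extension $\psi_1$ to the preimage $Y$ of $E_1$ in $U$.

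On $Y_0=Y\cap J$, the characters $\hat\psi$ and $\psi_1$ differ by an $E_1$-invariant linear character $\lambda$ of $E_0=Y_0/M\nor E_1$. Either $E_1$ is abelian, or $E_1'=[E_1',E_1]$ has order $3$. In both cases $E_0\cap E_1'\le[E_0,E_1]\le\ker\lambda$, so $\lambda$ extends to $E_1$. We may therefore assume that $\psi_1$ and $\hat\psi$ agree on $Y_0$. Then they have a common extension to $(J\cap U)Y$ by \cite[Lemma 6.8]{Nav18}. This subgroup has $p$-power index in $U_\psi$, since $D_{p'}\le J/S$.

The same argument applies to $\theta\in\Irr_0(B_0(S))$, with $(A,S,\theta)$ in place of $(U,M,\psi)$.
\end{proof}

Suppose for now that $F$ is a Frobenius endomorphism defining $\bG$ over $\mathbb F_q$. Let $d$ be the order of $q$ modulo $p$, or modulo $4$ if $p=2$. Let $\bS$ be a Sylow $d$-torus of $\bG$, and put
\[\bL=C_{\bG}(\bS),\qquad H=N_G(\bS),\qquad W=H/L.\]
By \cite[Theorems 5.14 and 5.19]{Mal07} we can choose $\bS$ so that
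\begin{equation}\label{malle}
N_S(Q)\le H,
\end{equation}
except possibly in three cases: $p=3$ and $S=\PSL_3^\epsilon(q)$ with $3\mid q-\epsilon$; $p=3$ and $S=G_2(q)$; or $p=2$ and $S=\PSp_{2n}(q)$ with $n\ge1$.

The next lemma does not use that $\bG$ is adjoint, and so applies also to the dual group.

\begin{lemma}\label{torus}
We have $L=L_p\times O_{p'}(L)$, where $L_p$ is the Sylow $p$-subgroup of $Z^\circ(\bL)^F$, and $C_H(L_p)=L$. If $d\le2$, then $\bL$ is a torus.
\end{lemma}

\begin{proof}
The group $[\bL,\bL]$ has no non-trivial $d$-torus, so $\Phi_d$ does not divide its order polynomial. Up to a power of $x$, that polynomial is a product of factors $x^m\pm1$ and $x^{8m}+x^{4m}+1$. It is divisible by $x^2-1$ unless $\bL$ is a torus. This settles the case $d\le2$. If $d>2$, then $p\ge5$, and any of these factors whose value at $q$ is divisible by $p$ is a multiple of $\Phi_d$. Hence $p\nmid|[\bL,\bL]^F|$ in all cases. Thus $L_p$ is a central Sylow $p$-subgroup of $L$, and the decomposition follows.

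Let $Y$ be the cocharacter group of $\bS$. Then $F$ acts on $Y$ as $q\phi$ with $\Phi_d(\phi)=0$, and $W$ acts faithfully and $\Z[\phi]$-linearly. Put $p_0=p$ if $p$ is odd, and $p_0=4$ otherwise. Embed $\Z[\phi]$ in $\Z_p$ so that $q\phi\equiv1\pmod{p_0}$, and let $Y_p=Y\otimes_{\Z[\phi]}\Z_p$. The Sylow $p$-subgroup of $\bS^F$ is isomorphic to $Y_p/(q\phi-1)Y_p$, which maps onto $Y_p/p_0Y_p$. A finite subgroup of $\GL(Y_p)$ acts faithfully on this last quotient. Hence $W$ acts faithfully on $L_p$.
\end{proof}

Proposition \ref{selfcent} lets us discard most of the awkward pairs $(S,p)$. In the next lemma $F$ is again arbitrary.

\begin{lemma}\label{list}
Suppose that $C_S(Q)\not\le Q$.
\begin{enumerate}
\item[(i)] If $p=2$, then $S$ is $E_6^\epsilon(q)$, or $\PSL_n^\epsilon(q)$ with $n$ not a power of $2$.
\item[(ii)] If $p$ is odd and bad for $\bG$, then $p=3$ and $S=E_7(q)$.
\item[(iii)] If $p$ divides $|D|$, then $S=\PSL_n^\epsilon(q)$ with $p\mid q-\epsilon$ and $n$ not a power of $p$.
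\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \cite[Theorem 7]{KM03}. Let $p$ be odd.

Suppose that $p\mid q-\epsilon$ and that $n$ is a power of $p$. A Sylow $p$-subgroup of $\SL_n^\epsilon(q)$ contains the $p$-part of the diagonal torus and permutes the basis vectors transitively, so it is absolutely irreducible. A $p'$-element of $\PSL_n^\epsilon(q)$ centralizing its image lifts to a $p'$-element centralizing it, and is therefore trivial. So $C_S(Q)\le Q$ for $S=\PSL_n^\epsilon(q)$. Hence (iii) will follow from (i) and (ii).

Let $p=3$, and let $S$ be of type $G_2$ or ${}^2F_4$. Some element of order $3$ in $Z(Q)$ has as its centralizer a group $\SL_3^\epsilon$ with center of order $3$; see \cite[Table 4.7.3A]{GLS98}. The previous paragraph gives $C_S(Q)\le Q$.

It remains to exclude $F_4(q)$, $E_6^\epsilon(q)$ and $E_8(q)$ for $p=3$, and $E_8(q)$ for $p=5$. In these cases $\bL$ is a maximal torus, and $W$ contains an element $w$ of order $p$ with no non-zero fixed vector on the cocharacter group of $\bL$. Indeed, for $d\le2$ the group $W$ contains a Coxeter element, and we take a power of it. For $E_8$ and $d=4$, the group $W$ is the centralizer of $v^5$, where $v$ has characteristic polynomial $\Phi_{20}$, and we take $w=v^4$.

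By \eqref{malle} and $G=SL$, the image of $Q$ is a Sylow $p$-subgroup of $W$, and we may assume that it contains $w$. Let $x$ be a $p'$-element of $C_S(Q)\le H$. It acts trivially on $L_p\cap S\le Q$ and on $L_p/(L_p\cap S)$, hence on $L_p$. So $x\in L$ by Lemma \ref{torus}. As $w$ fixes $x$, we get $x^p=xx^w\cdots x^{w^{p-1}}=1$. Thus $x=1$.
\end{proof}

\emph{From here until Theorem \ref{simple} we assume that $C_S(Q)\not\le Q$.} If $F$ is a Frobenius endomorphism, Lemma \ref{list} shows that we can arrange \eqref{malle}. Otherwise $S$ is a Suzuki or Ree group and $p\ge5$. In that case $Q$ is abelian of rank at most $2$, and $C_{\bG}(Q)$ is a maximal torus; see \cite[Section 8]{Mal07}. We then put $\bS=\bL=C_{\bG}(Q)$ and define $H$ and $W$ as before. Then \eqref{malle} and the first sentence of Lemma \ref{torus} hold, with $L_p=Q$.

Put $U=N_A(\bS)$ and $M=U\cap S=H\cap S$. The possible choices of $\bS$ are $G$-conjugate and $G=SL$, so $A=SU$. The Frattini argument gives $A=SN_U(Q)$, whence $N_A(Q)=N_S(Q)N_U(Q)\le U$. Also $M<S$, since $S$ cannot normalize the non-trivial $p$-subgroup $L_p$ of $A$. Thus $U$ is admissible. Since $|G:H|=|S:M|$, the group $H$ contains a Sylow $p$-subgroup of $G$.

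Let $\bG^*$ be the dual group, which is simply connected. Let $\bS^*$, $\bL^*$, $L^*_p$ and $H^*$ be the corresponding subgroups, so that $|H^*|=|H|$. We recall the following facts from \cite[Chapter 8]{CE04} and \cite[Proposition 13.30]{DM91}. The $F$-stable Levi subgroups $\bK\ge\bL$ correspond to the $F$-stable Levi subgroups $\bK^*\ge\bL^*$. There is an isomorphism $s\mapsto\hat s$ from $Z(\bK^*)^F$ onto the group of linear characters of $K$ of $r'$-order, compatible with restriction to $L$. It induces an isomorphism $L_p^*\to\Lin_p(L)$, compatible with the identification of $H^*/L^*$ with $W$. Put
\[\cN=\{\nu\in\Lin_p(L):p\nmid|H:H_\nu|\}.\]

\begin{lemma}\label{levi}
Let $\nu=\hat s\in\cN$. Then $C_{\bG^*}(s)$ is a Levi subgroup. Its dual $\bK_\nu$ is the unique largest $F$-stable Levi subgroup $\bK\ge\bL$ such that $\nu$ extends to an element of $\Lin_p(K)$. This extension $\tilde\nu\in\Lin_p(K_\nu)$ is unique, and $H_\nu=N_{K_\nu}(\bS)$.
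\end{lemma}

\begin{proof}
The centralizer of $s$ is connected. It is a Levi subgroup when $p$ is good, by \cite[Proposition 13.16]{CE04}. Otherwise Lemma \ref{list} leaves only $E_7$ with $p=3$ and $E_6$ with $p=2$. Here $\bL$ is a torus. As $\nu\in\cN$, the Weyl group of $C_{\bG^*}(s)$ has order divisible by $|W|_p$, which is $3^4$ or $2^7$, respectively. Its root system is given by a proper subdiagram of the extended Dynkin diagram \cite[Section 14.1]{MT11}. The maximal such subdiagrams are
\[E_7,\ A_1D_6,\ A_2A_5,\ A_1A_3A_3,\ A_7\qquad\text{and}\qquad E_6,\ A_1A_5,\ A_2A_2A_2.\]
Only the first in each list has a Weyl group of order divisible by $|W|_p$. So the centralizer is again a Levi subgroup.

The character $\nu$ extends to an element of $\Lin_p(K)$ exactly when $s\in Z(\bK^*)$, and this characterizes $\bK_\nu$. The extension is unique because $K=L\,O^{r'}(K)$. Finally $N_{K_\nu}(\bS)\le H_\nu$, and modulo $L$ both groups are isomorphic to $C_{H^*}(s)/L^*$.
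\end{proof}

For $\bK=\bK_\nu$, put $W_K=N_K(\bS)/L$, and let $\cU(K)$ be the set of unipotent characters in $\Irr_0(B_0(K))$.

\begin{lemma}\label{unip}
There is an $N_U(\bK)$-equivariant bijection $\Irr_{p'}(W_K)\to\cU(K)$, and $\Gamma$ acts trivially on both sets.
\end{lemma}

\begin{proof}
First let $F$ be a Frobenius endomorphism. The $d$-Harish-Chandra series of $K$ above $(\bL,1_L)$ is parametrized by $\Irr(W_K)$, by \cite[Theorem 3.2]{BMM93}. By \cite[Theorem 3.4]{CS13}, the parametrization can be chosen equivariant for $N_U(\bK)$.

By \cite[Corollary 6.6]{Mal07}, each unipotent character of $K$ of $p'$-degree lies in a series $(\bL,\lambda)$ for some unipotent $\lambda\in\Irr(L)$. By the same result, the character of the series $(\bL,1_L)$ labelled by $\eta$ has $p'$-degree if and only if $p\nmid\eta(1)$. Each pair $(\bL,\lambda)$ has central defect, by Lemma \ref{torus}. So each of these series lies in a single block, and non-conjugate pairs give different blocks; see \cite[Theorem 4.4]{CE94} and \cite[Th\'eor\`eme A]{Eng00}. The series $(\bL,1_L)$ contains $1_K$, so it is the one in $B_0(K)$. This gives the bijection.

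Now let $S$ be a Suzuki or Ree group. By \cite[Theorem 5.24]{BMM93}, the unipotent characters in $B_0(K)$ have $p'$-degree and are parametrized by the characters of the $p'$-group $W_K$. They are fixed by $N_U(\bK)$, by \cite[Theorem 2.5]{Mal08}. It suffices to show that $N_U(\bK)$ also fixes each character of $W_K$.

If $K=G$, then $U/H$ has odd order. Moreover $W$ is cyclic of order $2$, $4$, $6$ or $12$, is dihedral of order $16$, or is a central extension of $\Sym_4$ by a cyclic group of order $2$ or $4$. So $\Out(W)$ is a $2$-group, and $U$ induces inner automorphisms of $W$. If $K\ne G$, then $W_K$ fixes $\nu\ne1$. Thus $W_K$ acts faithfully on the quotient of $\Irr(Q/\Phi(Q))$ by its $W_K$-fixed points, and this quotient has order at most $p$. The group $N_U(\bK)$ acts on it by scalars, and so centralizes $W_K$.

It remains to consider $\Gamma$. Let $\zeta_n$ denote a primitive $n$th root of unity. By \cite{Gec03}, unipotent characters of $K$ take values in $\Q(\zeta_{60},\sqrt r)$, and in $\Q(\zeta_3)$ if $\bG$ has type $A$ or $E_6$. By Lemma \ref{list}(i) they are fixed by $\Gamma$. In the Frobenius case, $W_K$ is a reflection group over $\Q(\zeta_d)$, so its characters take values in that field \cite{Bes97}. As $d\mid p-1$ or $d\le2$, they are fixed by $\Gamma$. In the remaining case they are fixed because $p\nmid|W_K|$.
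\end{proof}

\begin{proposition}\label{adjoint}
There is a bijection $\tilde\Omega:\Irr_0(B_0(G))\to\Irr_0(B_0(H))$ that commutes with the action of $U\times\Gamma$ and with multiplication by $\Lin_p(G)$.
\end{proposition}

\begin{proof}
We parametrize both sets by $H$-classes of pairs.

By Lemma \ref{torus}, the group $H/O_{p'}(L)$ has a self-centralizing normal $p$-subgroup, so it has only one block. Hence $\Irr(B_0(H))$ consists of the characters lying over $\Lin_p(L)$. By Clifford theory and Lemma \ref{levi}, the members of $\Irr_0(B_0(H))$ are the characters
\[\psi(\nu,\eta)=\Ind_{H_\nu}^H(\tilde\nu\eta),\qquad\nu\in\cN,\quad\eta\in\Irr_{p'}(W_{K_\nu}).\]
The pair $(\nu,\eta)$ is unique up to $H$-conjugacy.

Let $\nu=\hat s\in\cN$ and $\bK=\bK_\nu$. By \cite[Theorem 13.25]{DM91}, the map
\[\lambda\longmapsto\chi(\nu,\lambda):=\pm R_{\bK}^{\bG}(\tilde\nu\lambda)\]
is a bijection from the unipotent characters of $K$ onto the Lusztig series $\cE(G,s)$. It does not depend on the choice of a parabolic subgroup \cite[Theorem 7.2]{BDR17}. The degree of $\chi(\nu,\lambda)$ is $|G:K|_{r'}\lambda(1)$, and $p\nmid|G:K|$ because $H_\nu\le K$.

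The characteristic function $f$ of $G^0$ depends only on semisimple parts. Thus ${}^*R_{\bK}^{\bG}(f)=f_K$ by \cite[Corollary 12.7]{DM91}. Since $\tilde\nu$ is trivial on $K^0$, adjunction gives
\[[\chi(\nu,\lambda),f]=\pm[\tilde\nu\lambda,f_K]=\pm[\lambda,f_K].\]
By \eqref{test}, we conclude that $\chi(\nu,\lambda)\in\Irr_0(B_0(G))$ if and only if $\lambda\in\cU(K)$.

Every $\chi\in\Irr_0(B_0(G))$ arises in this way. Indeed, $\chi\in\cE(G,s)$ for some $p$-element $s$, by \cite[Theorem 9.12]{CE04}. As $|G^*:C_{G^*}(s)|_{r'}$ divides $\chi(1)$, the element $s$ is central in a Sylow $p$-subgroup of $G^*$. We may take this subgroup inside $H^*$. Then $s\in C_{H^*}(L_p^*)=L^*$, and $\hat s\in\cN$.

Next, suppose that $s$ and $s^g$ lie in $L_p^*$, where $g\in G^*$. Then $\bS^*$ and $(\bS^*)^g$ are Sylow $d$-tori of the connected group $C_{\bG^*}(s^g)$, so they are conjugate under $C_{G^*}(s^g)$. Hence $s$ and $s^g$ are $H^*$-conjugate. For Suzuki and Ree groups the same conclusion follows from Burnside's fusion theorem. Therefore $\chi(\nu,\lambda)$ determines $(\nu,\lambda)$ up to $H$-conjugacy.

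Choose a bijection $\eta\mapsto\lambda_\eta$ as in Lemma \ref{unip} for one member of each $U$-orbit of the groups $\bK_\nu$, and transport it to the other members by $U$. Define
\[\tilde\Omega(\chi(\nu,\lambda_\eta))=\psi(\nu,\eta).\]
By the characterization of $\bK_\nu$ in Lemma \ref{levi}, this is a well-defined $U$-equivariant bijection. That characterization also shows that $\bK_\nu$ is unchanged when $\nu$ is replaced by $\nu^\tau$ with $\tau\in\Gamma$, or by $\mu_L\nu$ with $\mu\in\Lin_p(G)$. Lusztig induction commutes with Galois automorphisms, since Lefschetz numbers are integers. It commutes with multiplication by $\mu$, by \cite[Proposition 12.6]{DM91}. Using Lemma \ref{unip} we get
\begin{align*}
\chi(\nu,\lambda)^\tau&=\chi(\nu^\tau,\lambda),&\mu\,\chi(\nu,\lambda)&=\chi(\mu_L\nu,\lambda),\\
\psi(\nu,\eta)^\tau&=\psi(\nu^\tau,\eta),&\mu_H\,\psi(\nu,\eta)&=\psi(\mu_L\nu,\eta).
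\end{align*}
This completes the proof.
\end{proof}

To pass from $G$ to $S$ we need one more lemma.

\begin{lemma}\label{diag}
The group $D_p$ acts trivially on $\Irr_{p'}(S)$ and on $\Irr_{p'}(M)$.
\end{lemma}

\begin{proof}
By Theorem \ref{quoted}(b), these two sets are isomorphic as $\Out(S)$-sets, so we consider only $S$. By Lemma \ref{list}(iii), we may assume that $S=\PSL_n^\epsilon(q)$, where $p\mid q-\epsilon$ and $n$ is not a power of $p$. Let $X=\GL_n^\epsilon(q)$ and $Z=Z(X)$. View $\theta\in\Irr_{p'}(S)$ as a character of $\SL_n^\epsilon(q)$, and let $\chi\in\cE(X,s)$ lie over it. Let $t$ be the number of $X$-conjugates of $\theta$. We must show that $p\nmid t$.

As $X/\SL_n^\epsilon(q)$ is cyclic, $\chi(1)=t\theta(1)$, and $t$ is the number of linear characters of this quotient that fix $\chi$ under multiplication. Hence $t$ divides
\[a=|\{z\in Z:zs\text{ is conjugate to }s\}|=|C_{X/Z}(sZ):C_X(s)/Z|.\]
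On the other hand, $\chi(1)$ is divisible by $|X:C_X(s)|_{r'}=a\,|X/Z:C_{X/Z}(sZ)|_{r'}$. Since $p\nmid\theta(1)$, it follows that $[R,s]\le Z$ for some $R\in\Syl_p(X)$. In particular $s$ normalizes $R$.

By \cite{Wei55} and \cite{CF64}, we have $R=R_1\times R_2$, where each $R_i$ acts trivially on a non-zero subspace. Thus $R_i\cap Z=1$. The $p'$-part of $s$ centralizes $R$, by coprime action. The $p$-part $s_p$ lies in $R$, so $[R_i,s_p]\le R_i\cap Z=1$. Hence $s$ centralizes $R$. It follows that $p\nmid a$, and so $p\nmid t$.
\end{proof}

\begin{proposition}\label{generic}
Conditions $(*1)$ and $(*2)$ hold for $U=N_A(\bS)$.
\end{proposition}

\begin{proof}
Let $G_1$ be the preimage of $D_{p'}$ in $G$. By Proposition \ref{star3} we have $G_1\le J$, so Theorem \ref{AD} applies to $S\nor G_1$ and to $M\nor H\cap G_1$. The quotient $G/G_1$ is a cyclic $p$-group by Lemma \ref{list}(iii), and its character group is $\Lin_p(G)$.

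Let $\theta\in\Irr_0(B_0(S))$. By Lemma \ref{diag}, its extension in $B_0(G_1)$ is $G$-invariant, and so extends to $G$. All these extensions lie in $B_0(G)$. Conversely, each member of $\Irr_0(B_0(G))$ restricts irreducibly to $G_1$. Thus restriction identifies $\Irr_0(B_0(S))$ with the set of $\Lin_p(G)$-orbits on $\Irr_0(B_0(G))$. The same holds for $M$ and $H$. Hence $\tilde\Omega$ induces a bijection $\Omega$ as in $(*1)$.

Suppose that $\psi=\Omega(\theta)$ is $\Lambda$-fixed. Exactly one extension $\chi\in\Irr_0(B_0(G))$ of $\theta$ has $\delta(\chi)=1$. It is fixed by $U_\psi\times\Lambda$, and hence so is the extension $\tilde\psi=\tilde\Omega(\chi)$ of $\psi$.

Let $R\in\Syl_p(U_\psi)$. Then $R$ is a Sylow $p$-subgroup of $A_\theta=G\rtimes E_\theta$, so $R$ splits over $R\cap G=R\cap H$. The restriction of $\delta(\tilde\psi)$ to $R\cap H$ is fixed by $R$ and $\Lambda$. Extending it trivially on a complement proves $(*2)$.
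\end{proof}

We can now drop the standing assumptions and collect our results on simple groups.

\begin{theorem}\label{simple}
Let $S$ be a non-abelian simple group of order divisible by $p$, and let $Q\in\Syl_p(S)$. Either $C_{\Aut(S)}(Q)$ is a $p$-group, or $S$ satisfies $(*)$.
\end{theorem}

\begin{proof}
By Proposition \ref{sporadic}, Theorem \ref{quoted}(d) and the classification, we may assume that $S$ is in the setting of this section. Then $(*3)$ holds by Proposition \ref{star3}. Conditions $(*1)$ and $(*2)$ hold by Proposition \ref{selfcent} if $C_S(Q)\le Q$, and by Proposition \ref{generic} otherwise.
\end{proof}

\section{Theorems A and B for arbitrary finite groups}

In this section $G$ is any finite group. The following statement is the one suited to induction.

\begin{theorem}\label{main}
Let $C\nor G$ and $P\in\Syl_p(G)$. Then $m(G,C)=m(N_G(P),N_C(P))$.
\end{theorem}

\begin{proof}
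Let $(G,C)$ be a counterexample with $|G|+|C|$ minimal. By Theorem \ref{quoted}(a), we have $C\ne1$. By Lemma \ref{shrink} and minimality,
\begin{equation}\label{closure}
C\text{ is generated by the $G$-conjugates of }O_C=C\cap O_{p'}(N_G(P)).
\end{equation}
Note that $O_C$ centralizes $P$. Let $N\le C$ be a minimal normal subgroup of $G$. We distinguish three cases.

\medskip
\emph{Case 1: $N$ is a $p'$-group.} By \cite[Theorem 9.9]{Nav98} we have $\Irr(B_0(C))=\Irr(B_0(C/N))$, so $m(G,C)=m(G/N,C/N)$. For the same reason, $m(N_G(P),N_C(P))$ is unchanged on factoring out $N_N(P)$. The normalizer of $PN/N$ in $G/N$ is $N_G(P)N/N\cong N_G(P)/N_N(P)$, and it meets $C/N$ in $N_C(P)N/N$. So the result for $(G/N,C/N)$ gives a contradiction.

\medskip
\emph{Case 2: $N$ is an elementary abelian $p$-group.} By \eqref{closure}, $N$ is central in $C$. Let $X$ be $G$ or $N_G(P)$. Each member of $\cX(X,C\cap X)$ lies over a $P$-invariant $\nu\in\Irr(N)$, which is unique up to $N_G(P)$-conjugacy \cite[Lemma 9.3]{Nav18}. Fix such a $\nu$, and let $n(X)$ be the number of members lying over it. It suffices to show that $n(G)=n(N_G(P))$.

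The character $\nu$ is $\Gamma$-fixed, and $C\le G_\nu$. By the Clifford correspondence, $n(X)$ is the number of $\xi\in\cX(X_\nu,C\cap X)$ lying over $\nu$. For any such $\xi$, a suitable power of $\delta(\xi)_P$ is a $\Lambda$-fixed extension of $\nu$ to $P$. So if $\nu$ does not satisfy (L) in $G_\nu$, both numbers are $0$.

Otherwise, Lemma \ref{extend}(a) gives a $\Lambda$-fixed extension of $\nu$ in $\Lin_p(G_\nu)$. Multiplication by its restriction preserves $B_0(C\cap X)$. Hence $n(X)$ is the number of members of $\cX(X_\nu,C\cap X)$ that are trivial on $N$. As $N$ is a central $p$-subgroup of $C\cap X$, \cite[Theorem 9.10]{Nav98} gives
\[n(X)=m\big(X_\nu/N,(C\cap X)/N\big).\]
The result for $(G_\nu/N,C/N)$ now shows that $n(G)=n(N_G(P))$, a contradiction.

\medskip
\emph{Case 3: $N=S^t$, where $S$ is non-abelian simple of order divisible by $p$.} We use $A$, $Q$ and $J$ from Section 2, and identify $N$ with $S^t$ so that $P\cap N=Q^t$. Conjugation gives a homomorphism $\pi:G\to A\wr\Sym_t$ that is the identity on $N$.

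The $p'$-group $O_C$ centralizes $Q^t$, so $\pi(O_C)\le O_{p'}(C_A(Q))^t$. If $C_A(Q)$ were a $p$-group, then \eqref{closure} would force $C$ to centralize its non-abelian subgroup $N$. So $S$ satisfies $(*)$, by Theorem \ref{simple}. Also $\pi(C)\le J^t$, by \eqref{closure}.

Take $U$, $M$ and $\Omega$ as in $(*)$, and let $H=\pi^{-1}(U\wr\Sym_t)$. Then $G=NH$ and $H\cap N=M^t$, and $N_G(P)\le N_G(Q^t)\le H<G$. By minimality $m(H,C\cap H)=m(N_G(P),N_C(P))$. It therefore suffices to prove that
\begin{equation}\label{goal}
m(G,C)=m(H,C\cap H).
\end{equation}

Let $\chi\in\cX(G,C)$. The constituents of $\chi_N$ lie in $\Irr_0(B_0(N))$, and their number is prime to $p$. So $\Lambda$ fixes one of them, and hence all of them. The same holds for $\cX(H,C\cap H)$ and $M^t$. Applying $\Omega$ in each coordinate gives an $(H\times\Gamma)$-equivariant bijection $\theta\mapsto\psi$ from $\Irr_0(B_0(N))$ to $\Irr_0(B_0(M^t))$. It matches $G$-orbits with $H$-orbits, and $H_\psi=H\cap G_\theta$.

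Fix a $\Lambda$-fixed $\theta=\theta_1\times\dots\times\theta_t$ with $p\nmid|G:G_\theta|$, together with its image $\psi$. We will count the characters lying over $\theta$ and over $\psi$.

We claim that $\hat\theta=\hat\theta_1\times\dots\times\hat\theta_t\in\Irr(B_0(J^t))$ has a $\Lambda$-fixed extension $\theta^\#$ to $(A\wr\Sym_t)_\theta$. After conjugating by an element of $A^t$, we may assume that any two of the $\theta_i$ are equal or are not $A$-conjugate. The stabilizer is then a direct product of groups $A_{\theta_i}\wr\Sym_{t_i}$. By \eqref{fixedext}, $\hat\theta_i$ has a $\Lambda$-fixed extension to $A_{\theta_i}$. The $t_i$th tensor power of a representation affording it extends to the wreath product by permuting the factors. The values of the resulting character are products of values of the original one, so they are $\Lambda$-fixed. This proves the claim.

We have $C\le G_\theta$, because $\pi(C)\le J^t$. By the theorems of Clifford and Gallagher, the $\Lambda$-fixed members of $\Irr_{p'}(G)$ lying over $\theta$ are the distinct characters
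\[\Ind_{G_\theta}^G\big((\theta^\#\circ\pi)\beta\big),\qquad\beta\in\Irr_{p'}(G_\theta/N)\text{ fixed by }\Lambda.\]
The constituents of $(\theta^\#\circ\pi)\beta$ on $C$ are the characters $(\hat\theta\circ\pi)\gamma$, where $\gamma$ runs over the constituents of $\beta_{C/N}$. By Lemma \ref{product}, they lie in $B_0(C)$ exactly when $\beta$ lies over $B_0(C/N)$. So the number of members of $\cX(G,C)$ lying over $\theta$ is $m(G_\theta/N,C/N)$.

The same argument applies with $M$, $J\cap U$ and $U$ in place of $S$, $J$ and $A$. It shows that the number of members of $\cX(H,C\cap H)$ lying over $\psi$ is $m(H_\psi/M^t,(C\cap H)/M^t)$. The natural isomorphism $H_\psi/M^t\to G_\theta/N$ carries $(C\cap H)/M^t$ onto $C/N$, so the two numbers agree. Summing over orbits gives \eqref{goal}, the final contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $C=G$ in Theorem \ref{main}. Since $\Lambda$ was arbitrary, every subgroup of $\Gamma$ has the same number of fixed points on $\Irr_0(B_0(G))$ as on $\Irr_0(B_0(N_G(P)))$. The group $\Gamma$ acts on both sets through a finite quotient. By Burnside's theorem on marks, they are isomorphic $\Gamma$-sets.
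\end{proof}

\begin{proof}[Proof of Corollary C]
By Theorem B we may replace $G$ by $N=N_G(P)$. The characters in $B_0(N)$ are those of $N/O_{p'}(N)$. Those of $p'$-degree are the ones with $P'$ in their kernel. Among these, the $\sigma$-fixed characters are the ones with $\Phi(P)$ in their kernel; see \cite[Lemma 2.2]{RSV20}. This gives the two equalities.

Each of the two quotients $X$ in the statement is $p$-solvable with $O_{p'}(X)=1$. Hence $k(X)\le|X|_p$ by the solution of the $k(GV)$-problem \cite{GMRS04}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $N=N_G(P)$ and $X=N/\Phi(P)O_{3'}(N)$. By Corollary C, we have $k_{0,\sigma}(B_0(G))=k(X)\le|P:\Phi(P)|$.

Suppose that $|P:\Phi(P)|=9$. All character degrees of $X$ are prime to $3$, so $k(X)\equiv|X|\equiv0\pmod3$. A group with three classes has order $3$ or $6$. Therefore $k(X)\in\{6,9\}$.

Conversely, suppose that $k(X)\in\{6,9\}$. The group $P/\Phi(P)$ is a self-centralizing, elementary abelian, normal Sylow $3$-subgroup of $X$. The classification of groups with at most nine classes \cite{VV85} shows that it has order $9$. This is the case of a normal Sylow subgroup in \cite[Theorem A]{KMRS26}.
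\end{proof}

\begin{thebibliography}{KMRS26}

\bibitem[Alp76]{Alp76} {\sc J. L. Alperin}, Isomorphic blocks, \emph{J. Algebra} \textbf{43} (1976), 694--698.

\bibitem[Atlas]{Atlas} {\sc J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson}, \emph{Atlas of finite groups}, Clarendon Press, Oxford, 1985.

\bibitem[Bes97]{Bes97} {\sc D. Bessis}, Sur le corps de d\'efinition d'un groupe de r\'eflexions complexe, \emph{Comm. Algebra} \textbf{25} (1997), 2703--2716.

\bibitem[BDR17]{BDR17} {\sc C. Bonnaf\'e, J.-F. Dat and R. Rouquier}, Derived categories and Deligne--Lusztig varieties II, \emph{Ann. of Math.} \textbf{185} (2017), 609--670.

\bibitem[Bre]{Bre} {\sc T. Breuer}, Computations for some simple groups, \url{https://www.math.rwth-aachen.de/~Thomas.Breuer/ctblocks/}.

\bibitem[BMM93]{BMM93} {\sc M. Brou\'e, G. Malle and J. Michel}, Generic blocks of finite reductive groups, \emph{Ast\'erisque} \textbf{212} (1993), 7--92.

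\bibitem[CE94]{CE94} {\sc M. Cabanes and M. Enguehard}, On unipotent blocks and their ordinary characters, \emph{Invent. Math.} \textbf{117} (1994), 149--164.

\bibitem[CE04]{CE04} {\sc M. Cabanes and M. Enguehard}, \emph{Representation theory of finite reductive groups}, Cambridge University Press, 2004.

\bibitem[CS13]{CS13} {\sc M. Cabanes and B. Sp\"ath}, Equivariance and extendibility in finite reductive groups with connected center, \emph{Math. Z.} \textbf{275} (2013), 689--713.

\bibitem[CS26]{CS26} {\sc M. Cabanes and B. Sp\"ath}, The McKay conjecture on character degrees, \emph{Ann. of Math.} \textbf{203} (2026), 933--1032.

\bibitem[CF64]{CF64} {\sc R. Carter and P. Fong}, The Sylow $2$-subgroups of the finite classical groups, \emph{J. Algebra} \textbf{1} (1964), 139--151.

\bibitem[Che26]{Che26} {\sc S. Chen}, A reduction theorem for the Alperin--McKay--Navarro conjecture, arXiv:2609.33507.

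\bibitem[Dad77]{Dad77} {\sc E. C. Dade}, Remarks on isomorphic blocks, \emph{J. Algebra} \textbf{45} (1977), 254--258.

\bibitem[DM91]{DM91} {\sc F. Digne and J. Michel}, \emph{Representations of finite groups of Lie type}, Cambridge University Press, 1991.

\bibitem[Eng00]{Eng00} {\sc M. Enguehard}, Sur les $l$-blocs unipotents des groupes r\'eductifs finis quand $l$ est mauvais, \emph{J. Algebra} \textbf{230} (2000), 334--377.

\bibitem[Gec03]{Gec03} {\sc M. Geck}, Character values, Schur indices and character sheaves, \emph{Represent. Theory} \textbf{7} (2003), 19--55.

\bibitem[GRSV25]{GRSV25} {\sc E. Giannelli, N. Rizo, A. A. Schaeffer Fry and C. Vallejo}, Characters and Sylow $3$-subgroup abelianization, \emph{J. Algebra} \textbf{667} (2025), 824--864.

\bibitem[Gla66]{Gla66} {\sc G. Glauberman}, On the automorphism group of a finite group having no non-identity normal subgroups of odd order, \emph{Math. Z.} \textbf{93} (1966), 154--160.

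\bibitem[GMRS04]{GMRS04} {\sc D. Gluck, K. Magaard, U. Riese and P. Schmid}, The solution of the $k(GV)$-problem, \emph{J. Algebra} \textbf{279} (2004), 694--719.

\bibitem[GLS98]{GLS98} {\sc D. Gorenstein, R. Lyons and R. Solomon}, \emph{The classification of the finite simple groups, Number 3}, American Mathematical Society, 1998.

\bibitem[Gro82]{Gro82} {\sc F. Gross}, Automorphisms which centralize a Sylow $p$-subgroup, \emph{J. Algebra} \textbf{77} (1982), 202--233.

\bibitem[Isa76]{Isa76} {\sc I. M. Isaacs}, \emph{Character theory of finite groups}, Academic Press, 1976.

\bibitem[IMN07]{IMN07} {\sc I. M. Isaacs, G. Malle and G. Navarro}, A reduction theorem for the McKay conjecture, \emph{Invent. Math.} \textbf{170} (2007), 33--101.

\bibitem[IN02]{IN02} {\sc I. M. Isaacs and G. Navarro}, New refinements of the McKay conjecture for arbitrary finite groups, \emph{Ann. of Math.} \textbf{156} (2002), 333--344.

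\bibitem[Ket25]{Ket25} {\sc E. Ketchum}, Characters and the generation of Sylow $3$-subgroups for almost simple groups, arXiv preprint, 2025.

\bibitem[KMRS26]{KMRS26} {\sc E. Ketchum, J. M. Mart\'inez, N. Rizo and A. A. Schaeffer Fry}, Galois action on the principal block and generation of Sylow $3$-subgroups, arXiv:2602.14366.

\bibitem[KM03]{KM03} {\sc A. S. Kondrat'ev and V. D. Mazurov}, $2$-signalizers of finite simple groups, \emph{Algebra Logic} \textbf{42} (2003), 333--348.

\bibitem[Mal07]{Mal07} {\sc G. Malle}, Height $0$ characters of finite groups of Lie type, \emph{Represent. Theory} \textbf{11} (2007), 192--220.

\bibitem[Mal08]{Mal08} {\sc G. Malle}, Extensions of unipotent characters and the inductive McKay condition, \emph{J. Algebra} \textbf{320} (2008), 2963--2980.

\bibitem[MT11]{MT11} {\sc G. Malle and D. Testerman}, \emph{Linear algebraic groups and finite groups of Lie type}, Cambridge University Press, 2011.

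\bibitem[Nav98]{Nav98} {\sc G. Navarro}, \emph{Characters and blocks of finite groups}, Cambridge University Press, 1998.

\bibitem[Nav04]{Nav04} {\sc G. Navarro}, The McKay conjecture and Galois automorphisms, \emph{Ann. of Math.} \textbf{160} (2004), 1129--1140.

\bibitem[Nav18]{Nav18} {\sc G. Navarro}, \emph{Character theory and the McKay conjecture}, Cambridge University Press, 2018.

\bibitem[NRSV21]{NRSV21} {\sc G. Navarro, N. Rizo, A. A. Schaeffer Fry and C. Vallejo}, Characters and generation of Sylow $2$-subgroups, \emph{Represent. Theory} \textbf{25} (2021), 142--165.

\bibitem[NSV20]{NSV20} {\sc G. Navarro, B. Sp\"ath and C. Vallejo}, A reduction theorem for the Galois--McKay conjecture, \emph{Trans. Amer. Math. Soc.} \textbf{373} (2020), 6157--6183.

\bibitem[RSV20]{RSV20} {\sc N. Rizo, A. A. Schaeffer Fry and C. Vallejo}, Galois action on the principal block and cyclic Sylow subgroups, \emph{Algebra Number Theory} \textbf{14} (2020), 1953--1979.

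\bibitem[Ros23]{Ros23} {\sc D. Rossi}, The McKay conjecture and central isomorphic character triples, \emph{J. Algebra} \textbf{618} (2023), 42--55.

\bibitem[Ruh25]{Ruh25} {\sc L. Ruhstorfer}, The Alperin--McKay and blockwise Alperin weight conjectures for the prime $2$, \emph{Ann. of Math.} \textbf{201} (2025).

\bibitem[RSF25]{RSF25} {\sc L. Ruhstorfer and A. A. Schaeffer Fry}, The Isaacs--Navarro Galois conjecture, arXiv:2509.02300.

\bibitem[Sp\"a13]{Spa13} {\sc B. Sp\"ath}, A reduction theorem for the Alperin--McKay conjecture, \emph{J. reine angew. Math.} \textbf{680} (2013), 153--189.

\bibitem[Sp\"a25]{Spa25} {\sc B. Sp\"ath}, Extensions of characters in type D and the inductive McKay condition, II, \emph{Invent. Math.} \textbf{242} (2025).

\bibitem[SS70]{SS70} {\sc T. A. Springer and R. Steinberg}, Conjugacy classes, in \emph{Seminar on algebraic groups and related finite groups}, Lecture Notes in Math. \textbf{131}, Springer, 1970, 167--266.

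\bibitem[VV85]{VV85} {\sc A. Vera L\'opez and J. Vera L\'opez}, Classification of finite groups according to the number of conjugacy classes, \emph{Israel J. Math.} \textbf{51} (1985), 305--338.

\bibitem[Wei55]{Wei55} {\sc A. J. Weir}, Sylow $p$-subgroups of the classical groups over finite fields with characteristic prime to $p$, \emph{Proc. Amer. Math. Soc.} \textbf{6} (1955), 529--533.

\end{thebibliography}
\end{document}
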